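\documentclass[a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,indentfirst}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\bary}{\mathrm{bar}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\inn}[2]{\langle#1, #2\rangle}

\begin{document}

\title{Symmetrized Talagrand Inequalities for Log-Concave Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
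\maketitle

\begin{abstract}
We prove a symmetrized Talagrand inequality for every even log-concave probability measure on $\R^n$.
The cost is the Cram\'er transform of the measure, which is the largest possible convex cost, dilated by the factor $C\log^2(n+1)$.
This establishes the infimum convolution conjecture of Lata{\l}a and Wojtaszczyk up to that factor, in place of a power of $n$.
With the same loss, we also obtain the conjectured comparison of weak and strong moments and the conjectured Sudakov minoration for log-concave vectors.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $m$ be a probability measure on $\R^n$, and let $\Ent_m$ be the relative entropy with respect to $m$.
For a cost $c:\R^n\to[0,\infty]$, write $\Tc_c(\mu,\nu)$ for the infimum of $\E\,c(X-Y)$ over $X\sim\mu$ and $Y\sim\nu$.
Following Tsuji \cite{T}, we call
\begin{align}\label{ST}
\Tc_c(\mu,\nu)\leq \Ent_m(\mu)+\Ent_m(\nu)
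\end{align}
a {\it symmetrized Talagrand inequality}.
Its validity for all $\mu,\nu$ is the dual form of Maurey's property $(\tau)$ \cite{M}.
If $m=e^{-V}dx$ with $\nabla^2V\geq\kappa>0$, then \eqref{ST} always holds with $c(x)=\kappa|x|^2/4$.
Fathi showed that a symmetry assumption doubles this cost.

\begin{Thm}[\cite{F}]
Inequality \eqref{ST} holds with $c(x)=\kappa|x|^2/2$ if $V$ is even, $\nabla^2V\geq\kappa$ and $\nu$ is even.
It holds with $c(x)=|x|^2/2$ if $m$ is the standard Gaussian measure and $\nu$ is centered.
\end{Thm}

Tsuji \cite{T} replaced evenness by equality of barycenters together with bounds on the Hessians of the potentials.
Fradelizi, Gozlan, Sadovsky and Zugmeyer \cite{FGSZ} found sharp costs for rotation invariant measures.
Here we ask what remains when $m$ is only assumed to be log-concave.

The cost must then be adapted to $m$. Put
\[
\Lambda(\xi):=\log\int e^{\inn{\xi}{x}}\,dm(x),\qquad \Lambda^*(v):=\sup_{\xi\in\R^n}\{\inn{\xi}{v}-\Lambda(\xi)\}.
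\]
Suppose that $m$ is centered and $c$ is convex.
Taking $\nu=m$ and $\mu=e^{\inn{\xi}{\cdot}-\Lambda(\xi)}m$ in \eqref{ST}, Jensen's inequality gives $c(v)\leq\Lambda^*(v)$ at $v=\nabla\Lambda(\xi)$.
So no convex cost can be better than $\Lambda^*$.
The infimum convolution conjecture says that this is essentially the only obstruction.

\begin{Conj}[Lata{\l}a--Wojtaszczyk \cite{LW}]\label{IC}
There is a universal constant $\beta$ such that every even log-concave probability measure $m$ satisfies \eqref{ST} for all $\mu,\nu$ with $c=\Lambda^*(\cdot/\beta)$.
\end{Conj}

The conjecture was proved in \cite{LW} for product measures and for uniform measures on $\ell_p^n$-balls.
It implies the Kannan--Lov\'asz--Simonovits (KLS) conjecture, which is its infinitesimal version, and the large deviation inequality of Paouris \cite{P}.
For general $m$, Lata{\l}a and Nayar \cite{LN} obtained $\beta\leq Cn^{5/12}$.
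Better bounds for the KLS constant lower the exponent in their argument, but still leave a power of $n$.
A recent preprint \cite{OAI} gives a dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures, which covers the quadratic costs lying below $\Lambda^*$.
We do not use that result.
To our knowledge, no subpolynomial bound for $\beta$ was known in general.

Throughout, $C$ and $c$ denote positive universal constants (when $c$ is not a cost), and log-concave measures are assumed to have a density.
Our main result is the following.

\begin{Thm}\label{MT1}
Let $m$ be an even log-concave probability measure on $\R^n$, and let $\beta=C\log^2(n+1)$.
Then for all probability measures $\mu,\nu$ on $\R^n$,
\[
\Tc_{\Lambda^*(\cdot/\beta)}(\mu,\nu)\leq \Ent_m(\mu)+\Ent_m(\nu).
\]
\end{Thm}

We deduce it from a statement which does not require evenness.
For $X\sim m$ and $p\geq2$, let
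\[
M_p:=\{\xi\in\R^n ~|~ \E|\inn{\xi}{X}|^p\leq1\},\qquad \|v\|_{Z_p}:=\sup_{\xi\in M_p}\inn{\xi}{v}.
\]
The unit ball $Z_p$ of this norm is the {\it $L_p$-centroid body} of $m$.

\begin{Thm}\label{MT2}
Let $m$ be a centered log-concave probability measure on $\R^n$, let $p\geq2$, and let $\beta=C\log^2(n+1)$.
\begin{description}
\item{(1)} If $\nu$ is a probability measure with $\nu\leq e^pm$, then there are $X\sim m$ and $Y\sim\nu$ such that $\E\|X-Y\|_{Z_p}\leq\beta$.
\item{(2)} If $A$ is a Borel set with $m(A)\geq1/2$, then
\[
1-m(A+\beta Z_p)\leq e^{-p}(1-m(A)).
\]
\end{description}
\end{Thm}

Thus the concentration of linear functions determines the concentration of all functions, at every level of probability and in every norm.
For $f:\R^n\to\R$, let $\Lip_p(f)$ be its Lipschitz constant with respect to $\|\cdot\|_{Z_p}$.
If $f\in C^1$, then $\Lip_p(f)=\sup_x(\E|\inn{\nabla f(x)}{X}|^p)^{1/p}$.

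\begin{Cor}\label{MC}
Let $X$ be a centered log-concave vector in $\R^n$ and $p\geq2$. If $\Lip_p(f)<\infty$, then
\[
\big(\E|f(X)-\E f(X)|^p\big)^{1/p}\leq C\log^2(n+1)\,\Lip_p(f).
\]
In particular, for every norm $\|\cdot\|$ with dual norm $\|\cdot\|_*$,
\[
(\E\|X\|^p)^{1/p}\leq\E\|X\|+C\log^2(n+1)\sup_{\|\xi\|_*\leq1}\big(\E|\inn{\xi}{X}|^p\big)^{1/p}.
\]
\end{Cor}

The last inequality was conjectured in \cite{LW} with a universal constant.
Our method also applies to the Sudakov minoration conjecture of Lata{\l}a \cite{L} and Mendelson, Milman and Paouris \cite{MMP}, which is the next statement without the logarithm.

\begin{Thm}\label{MT3}
Let $X$ be an even log-concave vector in $\R^n$, $p\geq2$ and $r>0$.
Let $T\subset\R^n$ be a finite set with $\#T\geq e^p$ such that $(\E|\inn{t-t'}{X}|^p)^{1/p}\geq r$ for all distinct $t,t'\in T$. Then
\[
\E\max_{t\in T}\inn{t}{X}\geq\frac{c\,r}{\log^2(n+1)}.
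\]
\end{Thm}

We do not remove the logarithmic factors, so we do not prove these conjectures with universal constants (see Remark \ref{loss}).

The proof starts, as in \cite{T}, from the convexity of the entropy along optimal transport.
We add Gaussian noise to $m$ and $\nu$ and consider the displacement $D(x)$ of the optimal map.
Convexity shows that the potential of the smoothed measure is almost affine between $x$ and $x+D(x)$.
The difficulty is that this direction depends on $x$ in an uncontrolled way.
Our main observation is that the flatness survives when a part of the noise is removed.
This forces $D$ to carry only $O(p)$ nats of information at the relevant resolution, first conditionally and then, by a logarithmic Sobolev inequality, unconditionally.
A displacement which carries so little information is essentially a difference of barycenters of measures with entropy $O(p)$, and such barycenters lie in $CZ_p$.

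Section 2 collects the results we quote.
Section 3 contains three consequences of Eldan's stochastic localization, obtained by known techniques.
Section 4 is the core of the paper and bounds the information in the displacement.
Theorems \ref{MT1} and \ref{MT2} are proved in Section 5, and Corollary \ref{MC} and Theorem \ref{MT3} in Section 6.

\section{Preliminaries}

\subsection{Log-concave measures}

All the statements above are invariant under invertible linear maps.
From now on we therefore assume that $m$ is {\it isotropic}, that is, centered with covariance $\Id$, and that $X\sim m$.
Then $M_p$ is contained in the Euclidean unit ball.
For every seminorm and $1\leq p\leq q$ (see \cite[Section 2.4]{BGVV}),
\begin{align}\label{Borell}
(\E\|X\|^q)^{1/q}\leq C\frac qp(\E\|X\|^p)^{1/p},\quad\text{and hence}\quad Z_q\subset C\frac qpZ_p\quad(p\geq 2).
\end{align}

\begin{Thm}[\cite{K}]\label{Klartag}
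A log-concave probability measure $\eta$ on $\R^n$ with covariance matrix $A$ satisfies
\[
\mathrm{Var}_\eta(f)\leq C\log(n+1)\|A\|_{op}\int|\nabla f|^2\,d\eta .
\]
If $A=\Id$, it satisfies Cheeger's inequality $\eta^+(E)\geq\gamma^{-1}\min\{\eta(E),1-\eta(E)\}$ with $\gamma=C\sqrt{\log(n+1)}$, where $\eta^+$ is the boundary measure.
\end{Thm}

\begin{Thm}[{\cite[Section 3]{LW}}]\label{LWthm}
Let $m$ be even, isotropic and log-concave.
Assume that $m$ satisfies Cheeger's inequality with constant $\gamma^{-1}$, and that the conclusion of Theorem \ref{MT2}(2) holds with some $\beta$ for all $p\geq2$.
Put $\beta':=C\max\{\beta,\gamma\}$ and $Qf(x):=\inf_y\{f(y)+\Lambda^*((x-y)/\beta')\}$.
Then for every bounded measurable $f$,
\[
\int e^{Qf}\,dm\int e^{-f}\,dm\leq1 .
\]
\end{Thm}

We write $\bary(\eta)$ for the barycenter of $\eta$. The following fact is standard.

\begin{Lem}\label{bar}
For $p\geq2$ and every probability measure $\eta$ with $\Ent_m(\eta)<\infty$,
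\[
\|\bary(\eta)\|_{Z_p}\leq C\left(1+\frac{\Ent_m(\eta)}{p}\right).
\]
\end{Lem}

\begin{proof}
Let $\xi\in M_p$.
By \eqref{Borell}, $\E|\inn{\xi}{X}|^k\leq C_0^k\max\{1,k/p\}^k$ for all $k\geq 1$, with $C_0$ universal.
For $\lambda:=p/(2eC_0)$, the exponential series gives $\E e^{\lambda|\inn{\xi}{X}|}\leq e^{p/(2e)}+2\leq e^p$.
The Gibbs variational inequality then yields $\lambda\inn{\xi}{\bary(\eta)}\leq\Ent_m(\eta)+p$.
\end{proof}

\subsection{Optimal transport theory}

We refer to \cite{AGS,V1,V2} for this subsection.
Let $P=e^{-U}dx$ be a probability measure such that $U-\kappa|\cdot|^2/2$ is convex, where $\kappa>0$.
Then $P$ satisfies the Talagrand and logarithmic Sobolev inequalities
\begin{align}\label{TLS}
W_2^2(Q,P)\leq\frac2\kappa\Ent_P(Q),\qquad \Ent_P(Q)\leq\frac1{2\kappa}\int\Big|\nabla\log\frac{dQ}{dP}\Big|^2dQ .
\end{align}
In particular $|\bary(Q)-\bary(P)|^2\leq2\Ent_P(Q)/\kappa$. The covariance of $P$ is at most $\kappa^{-1}\Id$.

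Write $\Ent(\rho\,dx):=\int\rho\log\rho\,dx$.
If $(Y_0,Y_1)$ is an optimal coupling of two absolutely continuous measures for the cost $|x-y|^2$, then $\Ent$ is convex along the laws of $(1-\lambda)Y_0+\lambda Y_1$.
For compactly supported measures the same holds for the cost $\|x-y\|^2$, where $\|\cdot\|$ is any smooth and strongly convex norm; see \cite{O} and the concluding chapter of \cite{V2}.
In both cases $\Ent_m$ is convex as well, because $m$ is log-concave.

We also need the tangent form of this convexity, due to Cordero-Erausquin.

\begin{Thm}[\cite{C}; {\cite[Chapter 10]{AGS}}]\label{tangent}
Let $P=e^{-U}dx$ and $Q$ have finite second moments, where $U$ is smooth and convex and $\nabla U$ is Lipschitz.
If $x\mapsto x+D(x)$ is the optimal transport map from $P$ to $Q$, then
\[
\int\big(U(x+D(x))-U(x)-\inn{\nabla U(x)}{D(x)}\big)\,dP(x)\leq\Ent_P(Q).
\]
\end{Thm}

\subsection{Mutual information}

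The {\it mutual information} $I(Y;U)$ is the expected relative entropy of the conditional law of $Y$ given $U$ with respect to the law of $Y$.
Its conditional version is denoted by $I(Y;U\,|\,\zeta)$.
We use the chain rule and the data processing inequality freely.
The letters $G,G_0,G_1,G_2$ always denote standard Gaussian vectors in $\R^n$.

Let $D$ be a square integrable vector, $\zeta$ a random variable, and $G_0$ independent of $(D,\zeta)$.
Put $U_s:=sD+G_0$ and $e(s):=\E|D-\E[D\,|\,U_s,\zeta]|^2$.
The function $e$ is nonincreasing, and by \cite{GSV},
\begin{align}\label{IMMSE}
I(D;U_s\,|\,\zeta)=\int_0^sr\,e(r)\,dr,\quad\text{so}\quad \frac{s^2}2e(s)\leq I(D;U_s\,|\,\zeta)\leq\frac{s^2}2\E|D|^2 .
\end{align}

The next lemma is an entropic form of Sudakov's inequality.
Resampling from the posterior is a familiar device in Bayesian proofs of such bounds; compare \cite{Z}.

\begin{Lem}\label{Sud}
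Let $K,p>0$. Assume that
\[
\E\inn{D}{G}\leq K\big(p+I(D;G\,|\,\zeta)\big)
\]
for every coupling of $(D,\zeta)$ with a standard Gaussian vector $G$ which is independent of $\zeta$.
Then $I(D;K^{-1}D+G_0\,|\,\zeta)\leq2p$.
\end{Lem}

\begin{proof}
Put $J(s):=I(D;U_s\,|\,\zeta)$.
Let $D'$ be a conditionally independent copy of $D$ given $(U_s,\zeta)$, and set $G:=U_s-sD'$.
Since $(D',U_s,\zeta)$ has the same law as $(D,U_s,\zeta)$, the vector $G$ is standard Gaussian and independent of $\zeta$.
Given $(U_s,\zeta)$ it is independent of $D$, so $I(D;G\,|\,\zeta)\leq J(s)$. Moreover,
\[
\E\inn{D}{G}=\E\inn{D}{G_0}+s\E\inn{D}{D-D'}=s\,e(s).
\]
By \eqref{IMMSE}, $J'\leq K(p+J)$ almost everywhere, and $J(0)=0$.
Gronwall's lemma gives $J(1/K)\leq(e-1)p$.
\end{proof}

\section{Stochastic localization}

We use Eldan's process \cite{E1} in its filtering form; see \cite{KL} for the formulas below.
Let $(B_t)$ be a Brownian motion independent of $X$, put $\theta_t:=tX+B_t$, and let $(\Fc_t)$ be the filtration of $\theta$.
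The conditional law $m_t$ of $X$ given $\Fc_t$ is proportional to $e^{\inn{\theta_t}{x}-t|x|^2/2}m$, so it satisfies \eqref{TLS} with $\kappa=t$.
Let $a_t$ be its barycenter and $A_t$ its covariance matrix. Then $0\leq tA_t\leq\Id$.
The process $W_t:=\theta_t-\int_0^ta_s\,ds$ is an $(\Fc_t)$-Brownian motion, and
\[
da_t=A_t\,dW_t,\qquad dA_t=\sum_{k=1}^nH_{k,t}\,dW_t^k-A_t^2\,dt,
\]
where $H_{k,t}:=\int(x-a_t)_k(x-a_t)^{\otimes2}\,dm_t$.
Since $\|A_t\|_{HS}\leq\tr A_t\leq\E[|X|^2|\Fc_t]$, \eqref{Borell} gives
\begin{align}\label{moments}
(\E\|A_t\|_{HS}^4)^{1/4}\leq Cn .
\end{align}

The following estimate goes back to \cite{E1}; see \cite{KL} for the upper bound and \cite{BK} for the lower bound.
We include the proof.

\begin{Lem}\label{cov}
Let $\Omega_t:=\{\|A_t-\Id\|_{op}\leq1/2\}$. There is a universal $c_0>0$ such that
\[
\tau:=\frac{c_0}{\log^2(n+1)}
\]
satisfies $\tau\leq1/9$ and $\Pb(\Omega_t^c)\leq(n+1)^{-4}$ for all $t\leq\tau$.
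\end{Lem}

\begin{proof}
For a unit vector $u$, put $y:=x-a_t$ and $H:=\int\inn{y}{u}\,y^{\otimes2}\,dm_t$.
Then $\sum_k|H_{k,t}u|^2=\|H\|_{HS}^2$.
The Cauchy--Schwarz inequality and Theorem \ref{Klartag} give
\begin{align*}
\|H\|_{HS}^4=\Big(\int\inn{y}{u}\inn{Hy}{y}\,dm_t\Big)^2&\leq\|A_t\|_{op}\mathrm{Var}_{m_t}\inn{Hy}{y}\\
&\leq C\log(n+1)\|A_t\|_{op}^3\|H\|_{HS}^2 .
\end{align*}
Let $\rho$ be the first time at which $\|A_t-\Id\|_{op}=1/2$.
Before $\rho$ we thus have $\sum_kH_{k,t}^2\leq v\,\Id$ with $v:=C\log(n+1)$.

Let $M$ be the martingale part of $A$, stopped at $\rho$.
The second derivative of $\tr e^{M}$ in a symmetric direction $H$ is at most $\tr(e^MH^2)$.
Hence $e^{-\lambda^2vt/2}\,\tr e^{\lambda M_t}$ is a supermartingale for every $\lambda\in\R$.
Doob's inequality with $\lambda=\pm1/(4v\tau)$ yields
\[
\Pb\Big(\sup_{t\leq\tau}\|M_t\|_{op}\geq\frac14\Big)\leq2n\exp\Big(-\frac1{32v\tau}\Big).
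\]
The drift of $A$ up to time $\min\{\rho,\tau\}$ has norm at most $9\tau/4\leq1/4$.
So the same bound holds for $\Pb(\rho\leq\tau)$, and it suffices to take $c_0$ small.
\end{proof}

We fix this $\tau$ for the rest of the paper and put
\[
\sigma:=1/\tau=c_0^{-1}\log^2(n+1).
\]
The next lemma is a version of a martingale comparison used by Eldan and Lehec \cite{EL}.

\begin{Lem}\label{dom}
Let $(\Gamma_t)_{t\in[s,s']}$ be a progressively measurable process of symmetric matrices with $\Id/2\leq\Gamma_t\leq2\,\Id$.
On an extension of the probability space there is a standard Gaussian vector $G$, independent of $\Fc_s$, such that
\[
\E\Big[\int_s^{s'}\Gamma_t\,dW_t~\Big|~\Fc_s,G\Big]=\frac{\sqrt{s'-s}}2\,G .
\]
\end{Lem}

\begin{proof}
Let $W^*$ be an independent Brownian motion, $R_t:=(2\Gamma_t)^{-1}$ and $S_t:=(\Id-R_t^2)^{1/2}$.
Define $dW':=R\,dW+S\,dW^*$ and $dW'':=S\,dW-R\,dW^*$, both starting from $0$ at time $s$.
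By L\'evy's theorem $(W',W'')$ is a Brownian motion in $\R^{2n}$, independent of $\Fc_s$, and
\[
\Gamma\,dW=\tfrac12\,dW'+\Gamma S\,dW'' .
\]
Every square integrable variable measurable with respect to $\Fc_s$ and $W'$ is the sum of an $\Fc_s$-measurable variable and an It\^o integral against $W'$.
It is therefore orthogonal to $\int\Gamma S\,dW''$.
Take $G:=W'_{s'}/\sqrt{s'-s}$.
\end{proof}

As a first consequence we recover a comparison due to Bizeul and Klartag \cite{BK}.

\begin{Cor}\label{minor}
For every finite $S\subset\R^n$,
\[
\E\max_{\xi\in S}|\inn{\xi}{G}|\leq C\sqrt\sigma\;\E\max_{\xi\in S}|\inn{\xi}{X}| .
\]
\end{Cor}

\begin{proof}
Let $\Gamma_t$ be $A_t$ on $\Omega_t$ and $\Id$ elsewhere, and put $N:=\int_0^\tau\Gamma_t\,dW_t$.
By \eqref{moments} and Lemma \ref{cov}, $\E|a_\tau-N|^2\leq Cn^2(n+1)^{-2}\leq C$.
Lemma \ref{dom} and Jensen's inequality give
\[
\frac{\sqrt\tau}2\E\max_S|\inn{\xi}{G}|\leq\E\max_S|\inn{\xi}{N}|\leq\E\max_S|\inn{\xi}{X}|+C\max_S|\xi| .
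\]
Finally $|\xi|\leq C\,\E|\inn{\xi}{X}|$ by \eqref{Borell}.
\end{proof}

The measure $m$ need not satisfy a logarithmic Sobolev inequality.
It does satisfy one on average over any decomposition of $m$ into a mixture.
The proof follows the scheme of conservation of entropy along localization \cite{CE}.

\begin{Lem}\label{LSI}
Let $U$ be a random vector whose conditional density $q(u|x)$ given $X=x$ is positive and smooth in $x$. Then
\[
I(X;U)\leq\frac{3\sigma}2\,\E|\nabla_x\log q(U|X)|^2+C .
\]
\end{Lem}

\begin{proof}
Take $B$ independent of $(X,U)$.
Put $u_t:=\E[X\,|\,\Fc_t,U]-a_t$, $h(t):=\E|u_t|^2$ and $\varphi:=I(X;U\,|\,\theta_\tau)$.
The chain rule and \eqref{IMMSE} give
\begin{align}\label{split}
I(X;U)=\varphi+I(X;\theta_\tau)-I(X;\theta_\tau\,|\,U)=\varphi+\frac12\int_0^\tau h(t)\,dt .
\end{align}
In the filtration enlarged by $U$, the process $W$ has drift $u_t$, and $\E[X\,|\,\Fc_t,U]$ is a martingale.
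Hence $u_t+\int_0^tA_su_s\,ds$ is a martingale, and it has finite moments of all orders.
By It\^o's formula,
\[
h(t)\leq h(\tau)+2\int_t^\tau\E\inn{A_su_s}{u_s}\,ds .
\]
By \eqref{Borell}, $(\E|u_s|^8)^{1/4}\leq Cn$.
Together with \eqref{moments}, Lemma \ref{cov} and H\"older's inequality, this shows that $\Omega_s^c$ contributes at most $C$ to $\E\inn{A_su_s}{u_s}$.
Thus $\E\inn{A_su_s}{u_s}\leq2h(s)+C$.
Since $4\tau\leq1/2$, we obtain $\sup_{[0,\tau]}h\leq2h(\tau)+C$.

Now apply \eqref{TLS} with $P=m_\tau$ and with $Q$ the conditional law of $X$ given $(\theta_\tau,U)$, and take expectations. This gives
\[
h(\tau)\leq2\sigma\varphi,\qquad\varphi\leq\frac\sigma2\,\E|\nabla_x\log q(U|X)|^2 .
\]
By \eqref{split}, $I(X;U)\leq3\varphi+C$, and the claim follows.
\end{proof}

\section{The information carried by a displacement}

For $k=4,5,6$, put $X_k:=\theta_t/t$ with $t=\tau/k$.
By time inversion of Brownian motion,
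\[
X\longrightarrow X_4\longrightarrow X_5\longrightarrow X_6
\]
is a Markov chain with independent centered Gaussian increments, whose covariances are $4\sigma\Id$, $\sigma\Id$ and $\sigma\Id$.
Let $e^{-V_k}$ be the density of $X_k$.
The function $V_k$ is smooth and convex, $\nabla^2V_k\leq(k\sigma)^{-1}\Id$, and
\begin{align}\label{score}
\nabla V_k(X_k)=\theta_t-ta_t=\int_0^t(\Id-sA_s)\,dW_s,\qquad t=\tau/k .
\end{align}
We measure the flatness of $V_k$ by its Bregman divergence
\[
b_k(x,v):=V_k(x+v)-V_k(x)-\inn{\nabla V_k(x)}{v}\geq0 .
\]
For $v\in\R^n$ put $\delta_v(z):=V_4(z+v)-V_4(z)$.
Since $V_4$ is convex and $\nabla V_4$ is $(4\sigma)^{-1}$-Lipschitz,
\begin{align}\label{coco}
|\nabla\delta_v(z)|^2\leq\frac{b_4(z,v)}{2\sigma},\qquad\nabla^2\delta_v\leq\frac{1}{4\sigma}\Id .
\end{align}

\subsection{Flat directions}

For a probability measure $\nu$, let $\tilde\nu$ be its convolution with the centered Gaussian measure of covariance $6\sigma\Id$. Thus $X_6\sim\tilde m$.

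\begin{Lem}\label{brenier}
Let $p\geq2$ and $\nu\leq e^pm$. Let $x\mapsto x+D_\nu(x)$ be the optimal transport map from $\tilde m$ to $\tilde\nu$.
Then $D:=D_\nu(X_6)$ satisfies
\begin{align}\label{flat}
\E\,b_6(X_6,D)\leq p,\qquad\E|D|^2\leq C_1np^2,
\end{align}
where $C_1$ is universal.
\end{Lem}

\begin{proof}
The first bound follows from Theorem \ref{tangent} and $\Ent_{\tilde m}(\tilde\nu)\leq\Ent_m(\nu)\leq p$.
For the second, $\E|D|^2\leq W_2^2(m,\nu)\leq2n+2\int|y|^2d\nu$.
By H\"older's inequality and \eqref{Borell}, $\int|y|^2d\nu\leq e(\E|X|^{2p})^{1/p}\leq Cnp^2$.
\end{proof}

\begin{Def}
A random vector $D$ is {\it $p$-flat} if it satisfies \eqref{flat} and is a measurable function of $X_6$ and of a random variable independent of $(X,\theta)$.
\end{Def}

The next lemma says that a direction which is flat at one point remains flat, on average, after a part of the noise is removed.

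\begin{Lem}\label{prop}
For all $x,v\in\R^n$,
\[
\E[\,b_4(X_4,v)\,|\,X_6=x\,]\leq2\,b_6(x,v).
\]
Consequently, $\E\,b_4(X_4,D)\leq2p$ for every $p$-flat $D$.
\end{Lem}

\begin{proof}
The conditional law $P$ of $X_4$ given $X_6=x$ has density proportional to $\exp(-V_4(z)-|z-x|^2/(4\sigma))$.
A translation in the convolution integral defining $V_6$ shows that
\[
V_6(x+v)-V_6(x)=-\log\int e^{-\delta_v}\,dP,\qquad\nabla V_6(x)=\int\nabla V_4\,dP .
\]
Let $P'$ be the probability measure proportional to $e^{-\delta_v}P$. Then
\[
\int b_4(z,v)\,dP(z)-b_6(x,v)=\int\delta_v\,dP+\log\int e^{-\delta_v}\,dP=\Ent_{P'}(P).
\]
The density of $P'$ is proportional to $\exp(-V_4(z+v)-|z-x|^2/(4\sigma))$, so $P'$ satisfies \eqref{TLS} with $\kappa=1/(2\sigma)$.
By \eqref{coco},
\[
\Ent_{P'}(P)\leq\sigma\int|\nabla\delta_v|^2\,dP\leq\frac12\int b_4(z,v)\,dP(z).
\]
The last integral is finite because $b_4(z,v)\leq|v|^2/(8\sigma)$, and the first assertion follows.
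For the second, condition on $X_6$ and on the independent variable defining $D$.
\end{proof}

\subsection{The conditional estimate}

Given $X_5$, the vectors $X_4$ and $D$ are independent.
We may therefore couple them in a new way, at a price measured by mutual information.

\begin{Prop}\label{cond}
Let $p\geq2$ and let $D$ be $p$-flat.
For every coupling of $(D,X_5)$ with a standard Gaussian vector $G$ which is independent of $X_5$,
\[
\E\inn{D}{G}\leq K\big(p+I(D;G\,|\,X_5)\big),
\]
where $K:=C_2\sqrt\sigma$ and $C_2\geq1$ is universal.
\end{Prop}

\begin{proof}
{\bf Step 1.}
Let $P_x$ be the conditional law of $X_4$ given $X_5=x$. It satisfies \eqref{TLS} with $\kappa=1/\sigma$.
Put $\bar b(x,v):=\int b_4(z,v)\,dP_x(z)$.
We claim that for every probability measure $Q$ with $\Ent_{P_x}(Q)<\infty$,
\begin{align}\label{step1}
\int\inn{\nabla V_4(z)-\nabla V_5(x)}{v}\,dQ(z)\leq\frac32\,\bar b(x,v)+\Ent_{P_x}(Q).
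\end{align}
By convexity, $\inn{\nabla V_4(z)}{v}\leq\delta_v(z)$.
Also $\int\nabla V_4\,dP_x=\nabla V_5(x)$, so $\inn{\nabla V_5(x)}{v}=\int\delta_v\,dP_x-\bar b(x,v)$.
Hence the left hand side of \eqref{step1} is at most
\[
\int\delta_v\,dQ-\int\delta_v\,dP_x+\bar b(x,v).
\]
By \eqref{coco}, for all $z,z'$,
\[
\delta_v(z')-\delta_v(z)\leq|\nabla\delta_v(z)|\,|z'-z|+\frac{|z'-z|^2}{8\sigma}\leq\frac12b_4(z,v)+\frac{3|z'-z|^2}{8\sigma}.
\]
Integrate this against an optimal coupling of $P_x$ and $Q$, and use $W_2^2(Q,P_x)\leq2\sigma\Ent_{P_x}(Q)$.
This proves \eqref{step1}.

{\bf Step 2.}
By \eqref{score},
\[
N:=\nabla V_4(X_4)-\nabla V_5(X_5)=\int_{\tau/5}^{\tau/4}(\Id-tA_t)\,dW_t .
\]
Define $\widetilde N$ by the same integral, with the integrand replaced by $\Id$ on $\Omega_t^c$.
The new integrand lies between $\Id/2$ and $\Id$.
Since $0\leq tA_t\leq\Id$, Lemma \ref{cov} gives $\E|N-\widetilde N|^2\leq1/n$.
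By Lemma \ref{dom} there is a standard Gaussian vector $G_1$, independent of $X_5$, with
\begin{align}\label{step2}
\E[\widetilde N\,|\,X_5,G_1]=\sqrt{\tau/80}\;G_1 .
\end{align}

{\bf Step 3.}
Let $(D,X_5,G)$ be a coupling as in the statement. We may assume that $I(D;G\,|\,X_5)<\infty$.
The pairs $(X_5,G)$ and $(X_5,G_1)$ have the same law.
So we can adjoin random vectors $(X_4',\widetilde N')$, conditionally independent of $D$ given $(X_5,G)$, such that $(X_5,G,X_4',\widetilde N')$ has the law of $(X_5,G_1,X_4,\widetilde N)$.
Put $N':=\nabla V_4(X_4')-\nabla V_5(X_5)$.
By \eqref{step2} and \eqref{flat},
\[
\sqrt{\tau/80}\;\E\inn{D}{G}=\E\inn{D}{\widetilde N'}\leq\E\inn{D}{N'}+\sqrt{C_1}\,p .
\]
Apply \eqref{step1} with $x=X_5$, $v=D$ and $Q$ the conditional law of $X_4'$ given $(X_5,D)$, and take expectations:
\[
\E\inn{D}{N'}\leq\frac32\,\E\,\bar b(X_5,D)+I(D;X_4'\,|\,X_5).
\]
The last term is at most $I(D;G\,|\,X_5)$ by data processing.
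The quantity $\E\,\bar b(X_5,D)$ depends only on the law of $(X_5,D)$, so it can be computed on the original space.
There $X_4$ and $D$ are conditionally independent given $X_5$.
Hence it equals $\E\,b_4(X_4,D)$, which is at most $2p$ by Lemma \ref{prop}.
Combining these bounds completes the proof.
\end{proof}

\subsection{The unconditional estimate}

\begin{Prop}\label{uncond}
Let $p\geq2$, and let $D=\Phi(X_6)$ be $p$-flat, where $\Phi$ is deterministic.
If $G_0$ is independent of $(X,\theta)$ and $U:=K^{-1}D+G_0$, then
\[
I(D;U)\leq Cp .
\]
\end{Prop}

\begin{proof}
By Proposition \ref{cond} and Lemma \ref{Sud},
\[
J:=I(X_6;U\,|\,X_5)=I(D;U\,|\,X_5)\leq2p .
\]
Let $q(u|z)$ be the conditional density of $U$ given $X_5=z$.
As a function of $z$ it is the convolution of a bounded positive function with the Gaussian density of covariance $\sigma\Id$. Therefore
\[
\nabla_z\log q(u|z)=\sigma^{-1}\,\E[X_6-z\,|\,U=u,X_5=z].
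\]
The bound on barycenters following \eqref{TLS}, applied to the Gaussian law of $X_6$ given $X_5$, yields
\[
F:=\E|\nabla_z\log q(U|X_5)|^2\leq2J/\sigma .
\]

The conditional density of $U$ given $X=x$ is a Gaussian average of $q(u|\cdot)$ around $x$.
By the Cauchy--Schwarz inequality, the corresponding Fisher information is at most $F$.
Thus Lemma \ref{LSI} gives $I(X;U)\leq3\sigma F/2+C$.
Given $X$, the vector $X_5$ is Gaussian with covariance $5\sigma\Id$, so \eqref{TLS} gives $I(X_5;U\,|\,X)\leq5\sigma F/2$.
Since $X\to X_5\to X_6\to U$ is a Markov chain,
\begin{align*}
I(D;U)=I(X_6;U)&=I(X;U)+I(X_5;U\,|\,X)+I(X_6;U\,|\,X_5)\\
&\leq4\sigma F+C+J\leq9J+C .\qedhere
\end{align*}
\end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{MT2}(1)}

We first return from the smoothed measures to the original ones.

\begin{Lem}\label{desmooth}
Let $p\geq2$ and $\nu\leq e^pm$. There are $X\sim m$, $Y\sim\nu$ and a vector $D$ with the law of $D_\nu(X_6)$ such that
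\[
\E|Y-X-D|^2\leq72\sigma p .
\]
\end{Lem}

\begin{proof}
Let $m^x$ and $\nu^x$ be the normalizations of $e^{-|w-x|^2/(12\sigma)}dm(w)$ and $e^{-|w-x|^2/(12\sigma)}d\nu(w)$.
Then $m=\int m^x\,d\tilde m(x)$ and $\nu=\int\nu^y\,d\tilde\nu(y)$.
By \eqref{TLS} and the chain rule for the relative entropy,
\begin{align}\label{ds1}
\int W_2^2(\nu^y,m^y)\,d\tilde\nu(y)\leq12\sigma\int\Ent_{m^y}(\nu^y)\,d\tilde\nu(y)\leq12\sigma p .
\end{align}

Next we compare $m^x$ with $m^{x+v}$. Up to an additive constant,
\[
V_6(x)=\min_\eta\Big\{\Ent_m(\eta)+\int\frac{|w-x|^2}{12\sigma}\,d\eta(w)\Big\},
\]
and the minimum is attained at $m^x$.
Let $(w_0,w_1)$ be an optimal coupling of $m^x$ and $m^{x+v}$.
Test the formula for $V_6(x+v/2)$ with the law of $(w_0+w_1)/2$.
The convexity of $\Ent_m$ and the parallelogram identity give
\[
V_6\Big(x+\frac v2\Big)\leq\frac{V_6(x)+V_6(x+v)}2-\frac{\E|w_1-w_0-v|^2}{48\sigma}.
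\]
The left hand side is at least $V_6(x)+\inn{\nabla V_6(x)}{v}/2$. Hence
\begin{align}\label{ds2}
\E|w_1-w_0-v|^2\leq24\sigma\,b_6(x,v).
\end{align}

Now sample $x\sim\tilde m$, and put $D:=D_\nu(x)$ and $y:=x+D\sim\tilde\nu$.
Given $x$, glue optimal couplings of $(m^x,m^y)$ and of $(m^y,\nu^y)$; they can be chosen measurably in $x$ by \cite[Corollary 5.22]{V2}.
Let $X$ and $Y$ be the first and the last of the three resulting points.
Then $X\sim m$ and $Y\sim\nu$, and the estimate follows from \eqref{ds1}, \eqref{ds2} and Lemma \ref{brenier}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT2}(1)]
Take $X,Y,D$ from Lemma \ref{desmooth}, and put $\Delta:=Y-X$.
Let $G_1,G_2$ be independent of each other and of $(X,Y,D)$. Put
\[
s:=\frac1{\sqrt2K},\qquad G:=\frac{G_1+G_2}{\sqrt2},\qquad U:=s\Delta+G .
\]
Then $\sqrt2\,U$ is the sum of $U_1:=K^{-1}D+G_1$ and $U_2:=K^{-1}(\Delta-D)+G_2$.
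Since the two noises are independent, Proposition \ref{uncond}, \eqref{IMMSE} and Lemma \ref{desmooth} give
\begin{align}\label{info}
I((X,Y);U)=I(\Delta;U)\leq I(D;U_1)+I(\Delta-D;U_2)\leq Cp+\frac{36\sigma p}{K^2}\leq Cp .
\end{align}
We decompose
\[
\Delta=\E[Y|U]-\E[X|U]+R,\qquad R:=\Delta-\E[\Delta|U]=\frac{\E[G|U]-G}s .
\]

{\bf Step 1.}
The conditional laws of $X$ and of $Y$ given $U$ have expected entropies $I(X;U)$ and $I(Y;U)+\Ent_m(\nu)$ relative to $m$.
Both are at most $Cp$ by \eqref{info}. Lemma \ref{bar} therefore gives
\[
\E\big\|\E[X|U]\big\|_{Z_p}+\E\big\|\E[Y|U]\big\|_{Z_p}\leq C .
\]

{\bf Step 2.}
It remains to bound $R$.
If $S\subset M_p$ and $\#S\leq2e^p$, then $\E\max_S|\inn{\xi}{X}|\leq(\#S)^{1/p}\leq4$.
So Corollary \ref{minor} gives
\begin{align}\label{net}
\E\max_{\xi\in S}|\inn{\xi}{G}|\leq C\sqrt\sigma .
\end{align}
Suppose that $M_p$ contains $\lceil e^p\rceil$ points at mutual Euclidean distances at least $r$.
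Sudakov's inequality \cite[Section 3.3]{LT} and \eqref{net} then imply $r\sqrt p\leq C\sqrt\sigma$.
Consequently there is $S\subset M_p$ with $\#S\leq e^p$ such that every point of $M_p$ is within distance $r_0:=C\sqrt{\sigma/p}$ of $S$. Thus
\[
\E\|R\|_{Z_p}\leq\E\max_{\xi\in S}|\inn{\xi}{R}|+r_0\,\E|R| .
\]
By the formula for $R$, Jensen's inequality and \eqref{net}, the first term is at most $C\sqrt\sigma/s$.
By \eqref{IMMSE} and \eqref{info}, $\E|R|^2\leq Cp/s^2$, so the second term is also at most $C\sqrt\sigma/s$.
Since $1/s\leq C\sqrt\sigma$, we conclude that $\E\|\Delta\|_{Z_p}\leq C\sigma$.
\end{proof}

\subsection{Proofs of Theorem \ref{MT2}(2) and Theorem \ref{MT1}}

\begin{proof}[Proof of Theorem \ref{MT2}(2)]
Let $\beta_0=C\sigma$ be the constant obtained in part (1).
We show that for $\beta=C\beta_0$ and every measurable set $E$,
\begin{align}\label{expand}
m(E+\beta Z_p)\geq\min\{3/4,\,e^pm(E)\}.
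\end{align}
By inner regularity we may assume that $E$ is compact and $m(E)=e^{-q}>0$. Put $\nu:=e^qm|_E$.

If $q\leq2p$, apply part (1) with $2p$ in place of $p$.
Markov's inequality gives $m(E+4\beta_0Z_{2p})\geq3/4$, and \eqref{expand} follows from \eqref{Borell}.

Suppose that $q>2p$.
Choose a smooth and strongly convex norm with $\|\cdot\|_{Z_q}\leq\|\cdot\|\leq2\|\cdot\|_{Z_q}$.
Apply part (1) with $q$, and condition the coupling on the event $\|X-Y\|\leq4\beta_0$, which has probability at least $1/2$.
We obtain compactly supported probability measures $\nu_0\leq2e^qm|_E$ and $\nu_1\leq2m$ whose transport cost for $\|x-y\|^2$ is at most $16\beta_0^2$.

Take an optimal coupling of $\nu_0$ and $\nu_1$ for this cost, and condition it on the event $\|x-y\|\leq8\beta_0$, which again has probability at least $1/2$.
The result $(Y_0,Y_1)$ is an optimal coupling of its own marginals, and these are bounded by $4e^qm|_E$ and $4m$ respectively.
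Let $\lambda:=2p/q$, and let $\eta$ be the law of $(1-\lambda)Y_0+\lambda Y_1$.
It is concentrated on $E':=E+8\lambda\beta_0Z_q$. By Jensen's inequality and the convexity of $\Ent_m$,
\[
-\log m(E')\leq\Ent_m(\eta)\leq(1-\lambda)q+\log4 .
\]
Hence $m(E')\geq e^{2p}m(E)/4\geq e^pm(E)$.
Since $\lambda Z_q\subset CZ_p$ by \eqref{Borell}, this proves \eqref{expand}.

Finally, let $m(A)\geq1/2$, and let $E$ be the complement of $A+\beta Z_p$.
As $Z_p$ is symmetric, $E+\beta Z_p$ does not meet $A$.
So \eqref{expand} gives $\min\{3/4,e^pm(E)\}\leq1-m(A)\leq1/2$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT1}]
By Theorems \ref{MT2}(2) and \ref{Klartag}, Theorem \ref{LWthm} applies with $\beta'\leq C\log^2(n+1)$.
Let $f,g$ be bounded continuous functions with $g(x)-f(y)\leq\Lambda^*((x-y)/\beta')$ for all $x,y$.
Then $g\leq Qf$, and the Gibbs variational inequality gives
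\begin{align*}
\int g\,d\mu-\int f\,d\nu&\leq\Ent_m(\mu)+\Ent_m(\nu)+\log\Big(\int e^g\,dm\int e^{-f}\,dm\Big)\\
&\leq\Ent_m(\mu)+\Ent_m(\nu).
\end{align*}
We conclude by the Kantorovich duality for lower semicontinuous costs \cite[Theorem 1.3]{V1}.
Enlarging $\beta'$ only decreases the cost.
\end{proof}

\begin{Rem}\label{loss}
The factor $\log^2(n+1)$ comes from the choice of $\tau$ in Lemma \ref{cov}.
Let $P_n$ be the supremum of the Poincar\'e constants of isotropic log-concave measures on $\R^n$.
The same proofs give all our results with $P_n\log(n+1)$ in place of $\log^2(n+1)$.
A dimension-free bound for $P_n$ therefore leaves a single logarithm.
This last logarithm cannot be removed from Lemma \ref{cov}, as products of exponential measures show (see \cite{KL}).
\end{Rem}

\section{Applications to convex geometry}

\subsection{Weak and strong moments}

\begin{proof}[Proof of Corollary \ref{MC}]
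Let $M$ be a median of $f(X)$ and let $u\geq1$.
By \eqref{Borell}, $Z_{up}\subset CuZ_p$.
Apply Theorem \ref{MT2}(2), with $up$ in place of $p$, to the sets $\{f\leq M\}$ and $\{f\geq M\}$. This gives
\[
\Pb\big(|f(X)-M|>C\beta u\,\Lip_p(f)\big)\leq e^{-up}.
\]
Integrating in $u$, we get $(\E|f(X)-M|^p)^{1/p}\leq C\beta\,\Lip_p(f)$.
The same bound then holds for $|\E f(X)-M|$, which proves the first assertion.
For $f=\|\cdot\|$ we have
\[
\Lip_p(f)=\sup_{v\in Z_p}\|v\|=\sup_{\|\xi\|_*\leq1}\big(\E|\inn{\xi}{X}|^p\big)^{1/p},
\]
which gives the second.
\end{proof}

\subsection{Sudakov minoration}

Proposition \ref{cond} also shows that barycenters of measures with bounded density form sets of small Gaussian width.

\begin{Lem}\label{width}
Let $p\geq2$, and let $\nu_1,\dots,\nu_k\leq e^pm$ be probability measures with barycenters $v_1,\dots,v_k$. Then
\[
\E\max_{i}\inn{v_i}{G}\leq K(p+\log k).
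\]
\end{Lem}

\begin{proof}
Take $G$ independent of $(X,\theta)$, and let $\iota$ be the first index maximizing $\inn{v_i}{G}$.
By Lemma \ref{brenier}, $D:=D_{\nu_\iota}(X_6)$ is $p$-flat.
Since $\E D_{\nu_i}(X_6)=v_i$ for each $i$, we have $\E\inn{D}{G}=\E\max_i\inn{v_i}{G}$.
Given $(X_5,\iota)$, the vectors $D$ and $G$ are independent, so $I(D;G\,|\,X_5)\leq\log k$.
Now apply Proposition \ref{cond}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT3}]
We may assume that $\#T=\lceil e^p\rceil$.
Let $t,t'\in T$ be distinct.
By \eqref{Borell}, the Paley--Zygmund inequality and evenness, the half-space $\{x~|~\inn{t-t'}{x}\geq r/2\}$ has $m$-measure at least $e^{-Cp}$.
Let $v_{t,t'}$ be the barycenter of $m$ conditioned on this half-space.
Then $v_{t',t}=-v_{t,t'}$, so
\[
\|x\|_T:=\max_{t\neq t'}\inn{v_{t,t'}}{x}
\]
is a seminorm, and $\|t-t'\|_T\geq r/2$ for all distinct $t,t'\in T$.
Lemma \ref{width}, applied with $Cp$ in place of $p$, gives $\E\|G\|_T\leq C\sqrt\sigma\,p$.

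Put $w:=\E\max_{t\in T}\inn{t}{G}$.
By Sudakov's inequality, $T$ is covered by at most $e^{p/3}$ Euclidean balls of radius $\rho:=Cw/\sqrt p$.
By the dual Sudakov inequality \cite[Section 3.3]{LT}, each of these balls is covered by at most $e^{p/3}$ balls of the seminorm $\|\cdot\|_T$ of radius
\[
\varepsilon:=\frac{C\rho\,\E\|G\|_T}{\sqrt p}\leq C\sqrt\sigma\,w .
\]
Since $\#T>e^{2p/3}$, two points of $T$ lie in the same ball, and thus $r/2\leq2\varepsilon\leq C\sqrt\sigma\,w$.
Finally, Corollary \ref{minor} with $S=T-T$ and the evenness of $X$ give $w\leq C\sqrt\sigma\,\E\max_{t\in T}\inn{t}{X}$.
Hence $r\leq C\sigma\,\E\max_{t\in T}\inn{t}{X}$.
\end{proof}

\end{document}
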